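\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Open problem}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\LL}{\mathcal{L}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Products of real Gaussian matrices]{Width symmetry in products of real Gaussian matrices and the transition from Tracy--Widom to Gaussian fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest singular values of a product of independent real Gaussian matrices when the number of factors and their sizes vary together. Let $T$ be the sum of the reciprocals of the sizes. We prove that the fluctuations are GOE Tracy--Widom if $T\to0$ and Gaussian if $T\to\infty$, and we identify the limit when the sizes grow and $T$ tends to a positive constant. For complex matrices this transition is known through determinantal formulas.

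Our proof of the Tracy--Widom limit builds on the idea of swapping parameters, which Petrov and Tikhonov developed for the perturbed GUE corners process.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Products of Gaussian matrices}

Products of independent random matrices are a basic model in the theory of Lyapunov exponents and of disordered wires, and they describe deep linear networks at initialization. Fix $M\ge1$ and positive integers $N_0,\dots,N_M$, which we call the \emph{widths}. Let
\[
Y=X_MX_{M-1}\cdots X_1,
\]
where the $X_j$ are independent $N_j\times N_{j-1}$ matrices with independent standard Gaussian entries in $\F$. Our interest is in $\F=\R$, for which we set $\beta=1$. The proofs also cover $\F=\mathbb{C}$, $\beta=2$, with entries satisfying $\E|g|^2=1$. Put
\[
N=\min_{0\le j\le M} N_j,\qquad T=\sum_{j=0}^M\frac1{N_j},
\]
and let $\lambda_1\ge\dots\ge\lambda_N$ be the nonzero eigenvalues of $Y^*Y$.

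For a single large matrix, $\lambda_1$ has Tracy--Widom fluctuations. For many matrices of a fixed size, $\log\lambda_1$ is asymptotically Gaussian. Akemann, Burda and Kieburg \cite{ABK14} and Deift \cite{Deift} asked what happens when both the size and the number of factors grow. In the complex case the answer is a phase transition at $M\asymp N$, found in \cite{ABK19} and \cite{LWW}. Those works use the determinantal structure of the $\lambda_k$, which real products lack. The goal of this paper is to \textbf{establish the transition for real matrices}, with arbitrary widths.

\subsection{Tracy--Widom regime}

Let $u>0$ be the unique number for which the quantities $p_j=u/(N_j+u)$, $0\le j\le M$, add up to $1$. Define
\begin{equation}\label{eq:constants}
E=\frac1u\prod_{j=0}^M(N_j+u),\qquad
\rho=\frac12\Bigl(1-\sum_{j=0}^Mp_j^2\Bigr),\qquad
\sigma=\Bigl(\frac{\rho}{u^2}\Bigr)^{1/3}.
\end{equation}
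Denote by $\mathfrak a_1>\mathfrak a_2>\dots$ the Airy$_\beta$ point process, that is, the edge limit of the GOE ($\beta=1$) or the GUE ($\beta=2$). Its top point has the Tracy--Widom distribution.

\begin{theorem}\label{thm:TW}
Let $M$ and the widths vary in any way such that $T\to0$. Then, in the sense of finite-dimensional distributions,
\[
\bigl(\sigma^{-1}\log(\lambda_k/E)\bigr)_{k\ge1}\longrightarrow(\mathfrak a_k)_{k\ge1}.
\]
\end{theorem}

For square $N\times N$ factors the hypothesis is $M/N\to0$, and
\[
E=N^M\,\frac{(M+1)^{M+1}}{M^M},\qquad \sigma=\frac{M}{\bigl(2(M+1)N^2\bigr)^{1/3}}.
\]

\subsection{Crossover and Gaussian regimes}

The \emph{pivots} of a matrix $Z$ are the ratios $d_i=\det Z^{(i)}/\det Z^{(i-1)}$, where $Z^{(i)}$ is the upper left $i\times i$ corner and $\det Z^{(0)}=1$. Let $\xi_1,\xi_2,\dots$ be independent infinite column vectors with independent standard Gaussian entries in $\F$.

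\begin{theorem}\label{thm:cross}
For each $t>0$ there is a unique law of a summable random sequence $x_1\ge x_2\ge\dots>0$, independent of the $\xi_m$, such that the pivots of $\sum_m x_m\xi_m\xi_m^*$ are independent and
\begin{equation}\label{eq:lognormal}
\log d_i\sim\mathcal N\bigl(-t(i-1+1/\beta),\,2t/\beta\bigr),\qquad i\ge1.
\end{equation}
If $N\to\infty$ and $T\to t$, then $\bigl(\lambda_k/(N_0\cdots N_M)\bigr)_{k\ge1}\to(x_k)_{k\ge1}$ in the sense of finite-dimensional distributions.
\end{theorem}

Throughout the paper, $\theta=\beta/2$ and $\psi$ is the digamma function.

\begin{theorem}\label{thm:gauss}
Fix $k$, and let $T\to\infty$ with $N\ge k$. Put
\[
m_i=\sum_{j=0}^M\bigl(\psi(\theta(N_j-i+1))-\log\theta\bigr),\qquad
v_i=\sum_{j=0}^M\psi'(\theta(N_j-i+1)).
\]
Then the variables $(\log\lambda_i-m_i)/\sqrt{v_i}$, $1\le i\le k$, converge jointly to independent standard normal variables.
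\end{theorem}

Every sequence of products with $N\to\infty$ has a subsequence covered by one of the three theorems. Most of the work goes into Theorem \ref{thm:TW}.

\subsection{Swapping the widths}

Petrov and Tikhonov \cite{PT} start from the fact that the spectrum of a perturbed GUE matrix is symmetric in the perturbation parameters, while the spectra of its corners are not. They transpose neighboring parameters by Markov swap operators built from exponential jumps, and carry one parameter through the whole array. For parameters in arithmetic progression they find that the jumps amount, in distribution, to a deterministic shift. A discrete version appears in \cite{PS}.

We apply this mechanism to the spectra of the partial products $X_j\cdots X_1$, with the widths as parameters. Swaps carry any chosen width $n$ to the last factor without changing the law of $\lambda$. There, lowering $n$ by one means deleting a row. This makes each $\log\lambda_k$ near the edge jump to the left by about $\gamma_k/(n+u)$, where the $\gamma_k$ are independent gamma variables (exponential for $\beta=2$).

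To leading order these jumps again amount, in distribution, to a deterministic shift. We show that the next two corrections are given by two operators \emph{which do not depend on the width being changed} (Proposition \ref{prop:step}). Hence the corrections coming from different widths can be made to cancel. In this way we deform the product into a single inverse Wishart matrix, whose edge is understood. No local law or rigidity estimate for the product is needed.

\subsection{Related work}

For complex square factors, the three regimes are established in \cite{LWW}; see also \cite{ABK19}. Ahn \cite{Ahn} proved that the complex crossover is universal among unitarily invariant factors. Our contribution is the case $\beta=1$.

For real matrices and $M=1$, the Tracy--Widom limit goes back to Johnstone \cite{Joh}. For bounded $M$ and comparable widths, Theorem \ref{thm:TW} is close to what one can extract from results for regular square-root edges, such as \cite{LS} and \cite{HXX}. For fixed $N$ the Lyapunov exponents were computed by Newman \cite{New}. Hanin and Nica \cite{HN} showed that $T$ governs the log-normal limit of $\|Yv\|$ for a fixed vector $v$. Hanin and Paouris \cite{HP} proved joint normality of the top exponents for square factors when $M/N$ exceeds a power of $\log N$. Theorem \ref{thm:gauss} removes this restriction. To our knowledge, no limit law for $\lambda_1$ was known for real products with $M\to\infty$ and $M=O(N)$.

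Several of our tools are borrowed. The symmetry in the widths is the weak commutation relation of \cite{IK}. Rank one updates with gamma weights are classical, see \cite{FR} and, in the setting of corners processes, \cite{PX}. Comparing functions of the resolvent in small steps follows the Lindeberg method of \cite{TV} and \cite{EYY}, although we exchange parameters and not matrix entries. Expansions of symmetric functions of many small parameters in power sums are studied in \cite{GNU}. The moment bound in Lemma \ref{lem:tight} follows the loop equation method of \cite{BMP}, and the passage from corners to spectra in Section \ref{sec:pivots} follows \cite{OV}.

\subsection{Further questions}

The swaps rely on orthogonal invariance, so our proofs do not reach the following case.

\begin{question}
Do Theorems \ref{thm:TW} and \ref{thm:cross} hold for factors with independent non-Gaussian entries, after a change of centering?
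\end{question}

Theorem \ref{thm:cross} characterizes the crossover law but gives no formula for its distribution function.

\begin{question}
Is there a Pfaffian or Painlev\'e type formula for the law of $x_1$ when $\beta=1$?
\end{question}

\section{Markov kernels on spectra}

In this section we recall the symmetry in the widths and describe the effect of lowering one of them. We use standard facts on Wishart and Haar matrices from \cite{Mui}.

\subsection{Swaps}

A \emph{spectrum} is a finite list $\lambda=(\lambda_1\ge\dots\ge\lambda_r)$ of positive numbers. We write $1^n$ for the list of $n$ ones. For integers $n,\kappa\ge1$ define two Markov kernels on spectra:
\begin{itemize}
\item $\W_n$ sends $\lambda$ to the nonzero eigenvalues of $G\diag(\lambda)G^*$, where $G$ is an $n\times r$ standard Gaussian matrix;
\item $\V_\kappa$ sends $\lambda$ to the eigenvalues of $\diag(\lambda)(G^*G)^{-1}$, where $G$ is an $(r+\kappa)\times r$ standard Gaussian matrix.
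\end{itemize}
Kernels act on the right. The spectrum of $Y^*Y$ has law $1^{N_0}\W_{N_1}\cdots\W_{N_M}$.

A \emph{state} is a list $\nn=(n_0,\dots,n_M;\kappa)$ of positive integers. To it we attach the random spectrum with law $1^{n_0}\W_{n_1}\cdots\W_{n_M}\V_\kappa$.

\begin{lemma}\label{lem:swap}
All the kernels $\W_n$ and $\V_\kappa$ commute, and $1^m\W_n=1^n\W_m$. Hence the law attached to a state is symmetric in $n_0,\dots,n_M$, and any one of its $M+2$ parameters can be moved to the last kernel.
\end{lemma}

\begin{proof}
Let $Z\ge0$ be an $\ell\times\ell$ matrix with nonzero eigenvalues $\lambda$. Each kernel sends $\lambda$ to the nonzero spectrum of $Z^{1/2}BZ^{1/2}$, for a random matrix $B\ge0$ whose law is invariant under orthogonal (for $\beta=2$, unitary) conjugation. For $\W_n$ take $B=G^*G$ with $G$ of size $n\times\ell$. For $\V_\kappa$ take $B=(G^*G)^{-1}$ with $G$ of size $(\ell+\kappa)\times\ell$; the $r\times r$ corner of this matrix is inverse Wishart with $r+\kappa$ degrees of freedom.

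Applying the kernel of $B$ and then that of an independent $B'$ is the same as applying the kernel of $B^{1/2}B'B^{1/2}$. This matrix and $B'^{1/2}BB'^{1/2}$ are both invariant in law and have the same eigenvalues, so they have the same law. Finally, $1^m\W_n=1^n\W_m$ because $GG^*$ and $G^*G$ have the same nonzero eigenvalues.
\end{proof}

\subsection{Deleting a row}

A \emph{step} lowers one parameter of a state by one. Its \emph{label} is $n=n_j$ if it lowers $n_j$, and $n=-\kappa$ if it lowers $\kappa$, with the values taken before the step. Let $\gamma_1,\gamma_2,\dots$ be independent copies of $|g|^2$, where $g$ is a standard Gaussian in $\F$. They are gamma variables with mean $1$ and variance $1/\theta$. Put $D_\lambda(z)=\prod_k(1-\lambda_k/z)$.

\begin{proposition}\label{prop:rankone}
The spectra $\lambda$ and $\lambda^+$ before and after a step with label $n$ can be coupled so that
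\begin{equation}\label{eq:rankone}
D_{\lambda^+}(z)=D_\lambda(z)\Bigl(1+\frac1A\sum_{k=1}^r\frac{\gamma_k\lambda_k}{z-\lambda_k}\Bigr).
\end{equation}
Here the $\gamma_k$ are independent of $\lambda$. If $n>0$, then $r\le n$ and $A=\gamma_1+\dots+\gamma_n$. If $n<0$, then $A=-(\gamma_{r+1}+\dots+\gamma_{r+|n|})$. In both cases $\E A=n$.
\end{proposition}

\begin{proof}
Move the parameter to the last kernel by Lemma \ref{lem:swap}, and let $\mu$ be the input of that kernel.

Let $n>0$. The $n\times n$ matrix $H=G\diag(\mu)G^*$ is invariant in law, and the step passes to its corner of size $n-1$. So $\lambda^+$ is the nonzero spectrum of $H^{1/2}(1-\xi\xi^*)H^{1/2}$, where $\xi$ is an independent uniform unit vector. In an eigenbasis of $H$ we have $|\xi_k|^2=\gamma_k/A$. The formula for the determinant of a rank one perturbation gives \eqref{eq:rankone}.

Let $n=-\kappa$ and $W=G^*G$. Deleting a row of $G$ replaces $W$ by $W^{1/2}(1-vv^*)W^{1/2}$. Here $v$ is independent of $W$ and consists of $r$ coordinates of a uniform unit vector in $\F^{r+\kappa}$. We can write $(1-vv^*)^{-1}=1+gg^*/|A|$ with $g$ standard Gaussian in $\F^r$. So $\lambda^+$ is the spectrum of $K^{1/2}(1+gg^*/|A|)K^{1/2}$, where $K=W^{-1/2}\diag(\mu)W^{-1/2}$ has spectrum $\lambda$. This gives \eqref{eq:rankone} again.
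\end{proof}

\section{One step at the spectral edge}

In this section we show that a step acts near the edge as a shift, with corrections that do not depend on its label.

\subsection{Edge coordinates}

The numbers $u,\rho,\sigma$ are computed once from the original widths and \emph{stay fixed when the state changes}. Set $\delta=(u\rho)^{-1/3}$, so that
\begin{equation}\label{eq:relations}
\sigma=\rho\delta^2\le\delta^2,\qquad \sigma u=1/\delta,\qquad \sigma^2u=\rho\delta .
\end{equation}
We assume that $\delta\le1/4$, and consider only states with $\kappa\ge2u$. Constants denoted by $C$, or implied by $O(\cdot)$, never depend on $M$, the widths, or the state.

The \emph{center} $E(\nn)$ of a state is defined by
\begin{equation}\label{eq:center}
\log E(\nn)=-\log u+\sum_{j=0}^M\psi(n_j+u+1)-\psi(\kappa-u+1).
\end{equation}
A step with label $n$ multiplies the center by $e^{\sigma y}$, where
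\begin{equation}\label{eq:y}
y=y(n)=-\frac1{\sigma(n+u)}=-\frac{\delta u}{n+u},\qquad |y|\le\delta .
\end{equation}

Write the spectrum as $\lambda_k=E(\nn)e^{\sigma w_k}$. On the strip $0<\im w<\pi/\sigma$ define, with principal logarithms,
\[
\Lambda(w)=\sum_k\log\bigl(1-e^{\sigma(w_k-w)}\bigr)-\sigma uw .
\]
Its derivative is
\[
S(w)=\sum_kf_k(w)-\sigma u,\qquad f_k(w)=\frac{\sigma}{e^{\sigma(w-w_k)}-1}.
\]
The last two formulas also define $S$ and $f_k$ on the reflected strip. On the upper strip we have $\im f_k<0$.

We will use Harnack's inequality in the following form. If $F$ is holomorphic in $|w-\ii|<1$ and $\im F<0$, then for $w,w'$ within distance $3/4$ of $\ii$ and $m\ge1$,
\begin{equation}\label{eq:harnack}
|F(w)-F(w')|+|F^{(m)}(w)|\le C_m|\im F(w')| .
\end{equation}

\begin{lemma}\label{lem:products}
Consider a product of two or three factors, each of which is $f_k$ or one of its derivatives, evaluated at $\ii$ or $-\ii$. Its sum over $k$ is an affine function of finitely many derivatives of $S$ at $\pm\ii$, with deterministic, uniformly bounded coefficients. Moreover,
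\begin{equation}\label{eq:l2}
\sum_k|f_k(w)|^2\le C(1+|S(\ii)|)\qquad\text{for }|w-\ii|\le3/4 .
\end{equation}
\end{lemma}

\begin{proof}
In the variable $\zeta=(e^{\sigma w}-1)/\sigma$ we have $f_k=(1+\sigma\zeta_k)/(\zeta-\zeta_k)$, where $\zeta_k=\zeta(w_k)$. The function $(1+\sigma\zeta)^{m-1}f_k$ differs from $(1+\sigma\zeta_k)^m/(\zeta-\zeta_k)$ by a polynomial of degree at most $m-2$. Therefore, for any $m$ nonreal points $\eta_1,\dots,\eta_m$,
\[
\sum_k\prod_{l=1}^mf_k\big|_{\zeta=\eta_l}
=(-1)^{m-1}\bigl((1+\sigma\zeta)^{m-1}(S+\sigma u)\bigr)[\eta_1,\dots,\eta_m],
\]
where the brackets denote a divided difference in $\zeta$. The constant $\sigma u$ contributes $\pm\sigma^mu$, which is bounded for $m\ge2$ by \eqref{eq:relations}.

Differentiate in the $\eta_l$ and set each of them equal to $\zeta(\ii)$ or $\zeta(-\ii)$. These two points stay apart, and the change of variables is uniformly regular near them. This gives the first claim. For \eqref{eq:l2}, take $m=2$ with conjugate points and use \eqref{eq:harnack}.
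\end{proof}

\subsection{Jumps and the shift}

For $d\ge1$ put
\[
\jj\Lambda=\bigl(\im\Lambda(\ii),\Lambda'(\ii),\dots,\Lambda^{(d)}(\ii)\bigr)\in\R\times\mathbb C^d .
\]
The map $\jj$ is real linear and vanishes on real constants. A \emph{test function} is a function $\Phi=\varphi(\jj\Lambda)$ of the centered spectrum, with $\varphi$ real, smooth and compactly supported. The compact support is what will replace a priori estimates. The coordinate $\im\Lambda(\ii)$ will detect eigenvalues far to the right of the edge.

\begin{proposition}\label{prop:step}
For every test function $\Phi$ there are functions $\LL_2\Phi$ and $\LL_3\Phi$ of the centered spectrum with the following properties. They do not depend on the state or on the step. Each is a linear combination, with uniformly bounded coefficients, of finitely many test functions depending only on $\varphi$. For every step with $y$ as in \eqref{eq:y}, the value $\Phi^+$ after the step satisfies
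\begin{equation}\label{eq:expansion}
\E[\Phi^+\mid\lambda]=\Phi+y^2\LL_2\Phi+y^3\LL_3\Phi+O(\delta^{3/2}y^2).
\end{equation}
The implied constant depends only on $\varphi$.
\end{proposition}

\begin{proof}
All expectations in this proof are conditional on $\lambda$. Put
\[
\Xi=\sum_k(\gamma_k-1)f_k,\qquad \widetilde S=S+\Xi,\qquad \alpha=\frac{A-n}{n+u}.
\]
The last factor in \eqref{eq:rankone} equals $F/(\sigma A)$, where
\[
F=\sigma A+\sum_k\gamma_kf_k=\sigma(A+u)+\widetilde S .
\]
The center moves by $y$ in the coordinate $w$. Hence, up to a real constant,
\begin{equation}\label{eq:Lambdaplus}
\Lambda^+(w)=\Lambda(w+y)+\log\frac{F(w+y)}{\sigma A}.
\end{equation}
The logarithm is the principal one. Indeed, as a function of $z$ in the upper half-plane, the last factor in \eqref{eq:rankone} avoids the real axis and tends to $1$ at infinity.

\emph{Step 1: localization.} Since $\im F<0$, inequality \eqref{eq:harnack} gives $|F'/F|\le C$ at $\ii+y$. Differentiating \eqref{eq:Lambdaplus} and applying \eqref{eq:harnack} to $S$, we obtain
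\[
|S(\ii)|\le C|S(\ii+y)|\le C\bigl(|S^+(\ii)|+1\bigr).
\]
So there is $R=R(\varphi)$ such that, if $|S(\ii)|>R$, then $\Phi^+=0$ and $\jj\Lambda$ lies outside the support of $\varphi$. The functions $\LL_m\Phi$ defined below vanish outside that support. We may therefore assume that $|S(\ii)|\le R$.

\emph{Step 2: moments.} Let $\|\cdot\|$ be the supremum over $|w-\ii|\le1/2$. By \eqref{eq:l2} and the Marcinkiewicz--Zygmund inequality, all moments of $\Xi(w)$ are bounded for $|w-\ii|\le3/4$. By Cauchy's formula and \eqref{eq:harnack}, all moments of $B=(1+\|\widetilde S\|)^4$ are bounded. Since $|n|\le2|n+u|$, we also have
\begin{equation}\label{eq:alpha}
\E|\alpha|^q\le C_q|n+u|^{-q/2}=C_q(\sigma|y|)^{q/2},\qquad q\ge1 .
\end{equation}
Consequently, the event
\[
\mathcal G=\bigl\{|\alpha|\le1/2,\ |y|\,\|\widetilde S\|\le1/4\bigr\}
\]
fails with probability $O(|y|^q)$ for every $q$. By H\"older's inequality, inserting or removing its indicator in the expectations below costs $O(y^4)$.

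On $\mathcal G$ the numbers $A+u$ and $A$ have the same sign. Thus \eqref{eq:Lambdaplus} gives $\Phi^+=g(y,\tilde y)$, where $\tilde y=y/(1+\alpha)$ and
\[
g(a,b)=\varphi\Bigl(\jj\bigl[\Lambda(\cdot+a)+\log\bigl(1-b\widetilde S(\cdot+a)\bigr)\bigr]\Bigr).
\]
For $|a|\le|y|$ and $|b|\le2|y|$, the derivatives of $g$ of order at most four are $O(B)$. Moreover,
\begin{equation}\label{eq:first}
\partial_ag(0,0)=\nabla\varphi\cdot\jj S,\qquad \partial_bg(0,0)=-\nabla\varphi\cdot\jj\widetilde S,
\end{equation}
where $\nabla\varphi$ is evaluated at $\jj\Lambda$.

\emph{Step 3: removing $\alpha$.} On $\mathcal G$ we have $\tilde y-y=-y\alpha+O(|y|\alpha^2)$, so
\[
g(y,\tilde y)-g(y,y)=y\alpha\,\nabla\varphi\cdot\jj\widetilde S+O\bigl(B|y|\alpha^2+By^2|\alpha|\bigr).
\]
If $n<0$, then $\alpha$ is centered and independent of $\widetilde S$, and the first term has mean zero. If $n>0$, then
\[
\E[\alpha\widetilde S]=\frac{S+\sigma u}{\theta(n+u)} .
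\]
As $\jj$ annihilates the constant $\sigma u$, the first term has mean $O(|y|/(n+u))=O(\sigma y^2)$. By \eqref{eq:alpha}, the remainder has mean $O(\sigma y^2+y^2\sqrt{\sigma|y|})$. Both are $O(\delta^{3/2}y^2)$.

\emph{Step 4: expansion.} Expand $g(y,y)$ in $y$ to third order. The remainder is $O(By^4)$, and $y^4\le\delta^2y^2$. By \eqref{eq:first}, the linear coefficient is $-\nabla\varphi\cdot\jj\Xi$, which has mean zero. This is the cancellation between the jumps and the shift.

Define $\LL_m\Phi$, $m=2,3$, as the mean of the coefficient of $y^m$. The law of $\Xi$ given the $w_k$ is the same for all steps, so $\LL_m\Phi$ does not depend on the state or the step. We have proved \eqref{eq:expansion}.

It remains to describe $\LL_m\Phi$. The coefficient of $y^m$ is a sum of derivatives of $\varphi$ at $\jj\Lambda$, multiplied by polynomials in the derivatives of $S$ and $\Xi$ at $\pm\ii$. These polynomials have degree at most three in $\Xi$. The second and third moments of $\Xi$ and its derivatives are constant multiples of the sums in Lemma \ref{lem:products}. So $\LL_m\Phi$ is a sum of derivatives of $\varphi$, multiplied by polynomials in the derivatives of $S$ at $\pm\ii$ with bounded coefficients.

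On the support of $\varphi$, all these derivatives of $S$ are bounded by \eqref{eq:harnack}. We can thus multiply each term by a fixed smooth cutoff in the new variables without changing its value. Each term then becomes a bounded multiple of a test function.
\end{proof}

\section{Comparison with a Wishart matrix and the Tracy--Widom limit}

In this section we combine many steps and prove Theorem \ref{thm:TW}. By Lemma \ref{lem:swap} we may assume that $N_0=N$, so that $p_0$ is the largest of the $p_j$.

\subsection{A path of states}

Put $\varepsilon=1-p_0$ and $q=\sum_{j\ge1}p_j^2$, and note that $q\le\varepsilon(1-\varepsilon)$. For $s\in[0,1]$ define $p_j(s)=sp_j$ for $j\ge1$, and
\[
p_*(s)=(1-s)\,\frac{\varepsilon(2-\varepsilon-s\varepsilon)-(1+s)q}{2(1-s\varepsilon)},\qquad
p_0(s)=1-s\varepsilon-p_*(s).
\]
Since $p_0(s)^2-p_*(s)^2=(1-s\varepsilon)(1-s\varepsilon-2p_*(s))=p_0^2+(1-s^2)q$, we have
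\begin{equation}\label{eq:conserved}
\sum_{j=0}^Mp_j(s)+p_*(s)=1,\qquad \sum_{j=0}^Mp_j(s)^2-p_*(s)^2=1-2\rho .
\end{equation}
The numerator of the fraction defining $p_*(s)$ lies between $\varepsilon(1-s)$ and $2\varepsilon(1-s\varepsilon)$. Therefore
\begin{equation}\label{eq:range}
\tfrac12(1-s)^2\varepsilon\le p_*(s)\le(1-s)\varepsilon,\qquad 1-\varepsilon\le p_0(s)\le1-\tfrac12\varepsilon .
\end{equation}
In particular, $\rho=p_*(0)$ lies in $[\varepsilon/2,\varepsilon]$. Using $1/u=\sum_j1/(N_j+u)\le T$, we get
\begin{equation}\label{eq:deltaT}
\delta^3\le\frac2{u\varepsilon}=2\Bigl(\frac1u+\frac1{N_0}\Bigr)\le4T .
\end{equation}

Define parameters with values in $(0,\infty]$ by
\[
n_j(s)=\frac u{p_j(s)}-u,\qquad \kappa(s)=u+\frac u{p_*(s)}\ge 2u.
\]
At $s=1$ they equal $(N_0,\dots,N_M;\infty)$. At $s=0$ they equal $(N^\circ,\infty,\dots,\infty;\kappa^\circ)$, where
\[
N^\circ=\frac{u\rho}{1-\rho},\qquad \kappa^\circ=\frac{u(1+\rho)}{\rho}.
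\]
Let $N^*=\lceil N^\circ\rceil$ and $\kappa^*=\lceil\kappa^\circ\rceil$, and let $\lambda^*$ have law $1^{N^*}\V_{\kappa^*}$. This is the spectrum of an inverse Wishart matrix. We center the product spectrum $\lambda$ and the spectrum $\lambda^*$ at $\widehat E$ and $E^*$, respectively, where
\begin{align*}
\log\widehat E&=-\log u+\sum_{j=0}^M\psi(N_j+u+1),\\
\log E^*&=-\log u+\psi(N^*+u+1)-\psi(\kappa^*-u+1).
\end{align*}

\begin{proposition}\label{prop:compare}
For every test function, $|\E\Phi(\lambda)-\E\Phi(\lambda^*)|\le C\delta^{1/2}$.
\end{proposition}

\begin{proof}
Let $L$ be an integer larger than $(M+2)u^2$, $\kappa^*$ and all the widths. Replace each parameter $n(s)$ of the path by $\min(\lceil n(s)\rceil,L)$, and let $s$ decrease from $1$ to $0$. If several parameters change at once, change them one at a time. We obtain states $\nn_0,\dots,\nn_K$. Consecutive states $\nn_l$ and $\nn_{l+1}$ differ by a step in one direction or the other, whose value \eqref{eq:y} we denote by $y_l$.

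For $m=2,3$ set
\[
P_m(\nn)=\sum_{j=0}^M\sum_{n>n_j}y(n)^m+\sum_{n>\kappa}y(-n)^m .
\]
A step increases $P_m$ by $y^m$. Put $\hat p_j=u/(n_j+u)$ and $\hat p_*=u/(\kappa-u)$. Comparing sums with integrals, we get, along the path,
\[
P_2=\delta^2u\Bigl(\sum_j\hat p_j+\hat p_*\Bigr)+O(\delta^2),\qquad
P_3=-\frac{\delta^3u}2\Bigl(\sum_j\hat p_j^2-\hat p_*^2\Bigr)+O(\delta^3).
\]
Here the error contributed by one parameter is $O(\delta^m\hat p^m)$, and the sum of all the $\hat p^2$ is bounded. Rounding changes each $p(s)$ by at most $p(s)^2/u$, and truncation changes it by at most $u/L$. So \eqref{eq:conserved} implies
\begin{equation}\label{eq:balance}
|P_m(\nn_l)-P_m(\nn_0)|\le C\delta^2\qquad\text{for all $l$ and $m=2,3$.}
\end{equation}

The functions $p_j(s)$, $j\ge1$, are monotone, and their total variations add up to $\varepsilon$. Each of $p_0(s)$ and $p_*(s)$ is a quadratic divided by a linear function, so it has at most three monotone pieces. By \eqref{eq:range}, its total variation is at most $3\varepsilon$. Applying the estimate for $P_2$ to each parameter and each monotone piece, we find
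\begin{equation}\label{eq:length}
\sum_ly_l^2\le C\delta^2(u\varepsilon+1)\le C/\delta .
\end{equation}

Let $c_0(l)$, $c_2(l)$, $c_3(l)$ be the expectations of $\Phi$, $\LL_2\Phi$, $\LL_3\Phi$ in the state $\nn_l$. They are bounded. Proposition \ref{prop:step}, applied to the test functions that make up $\LL_m\Phi$, gives
\[
|c_m(l+1)-c_m(l)|\le Cy_l^2,\qquad m=2,3.
\]
Applied to $\Phi$, it then gives, for either direction of the step,
\[
c_0(l+1)-c_0(l)=\sum_{m=2,3}c_m(l)\bigl(P_m(\nn_{l+1})-P_m(\nn_l)\bigr)+O(\delta^{3/2}y_l^2).
\]
Sum over $l$ and use summation by parts. By \eqref{eq:balance} and \eqref{eq:length},
\[
|c_0(K)-c_0(0)|\le C\delta^2\Bigl(1+\sum_ly_l^2\Bigr)+C\delta^{3/2}\sum_ly_l^2\le C\delta^{1/2}.
\]

Finally, let $L\to\infty$ with everything else fixed. By the law of large numbers, $\W_L$ followed by division by $L$ tends to the identity, and so does $\V_L$ followed by multiplication by $L$. These factors of $L$ match those in \eqref{eq:center}. Hence $c_0(0)\to\E\Phi(\lambda)$ and $c_0(K)\to\E\Phi(\lambda^*)$.
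\end{proof}

\subsection{The Wishart endpoint}

We use the following known result.

\begin{theorem}[{\cite[Theorem I.1.1 and Section I.5]{FS}}]\label{thm:FS}
Let $\mu_1\le\mu_2\le\dots$ be the eigenvalues of $G^*G$, where $G$ is an $m\times n$ standard Gaussian matrix over $\F$. If $n\to\infty$ and $\limsup n/m<1$, then
\[
\Bigl(\frac{(\sqrt m-\sqrt n)^2-\mu_k}{(\sqrt m-\sqrt n)(n^{-1/2}-m^{-1/2})^{1/3}}\Bigr)_{k\ge1}\longrightarrow(\mathfrak a_k)_{k\ge1}
\]
in the sense of finite-dimensional distributions.
\end{theorem}

Let us match the constants. For $n=N^\circ$ and $m=N^\circ+\kappa^\circ=u/(\rho(1-\rho))$ we have $n\ge\delta^{-3}$ and $n/m=\rho^2\le1/4$. Also,
\[
\omega^\circ:=(\sqrt m-\sqrt n)^2=\frac{u(1-\rho)}\rho=\frac{u(\kappa^\circ-u)}{N^\circ+u},
\]
and the denominator in Theorem \ref{thm:FS} equals $\sigma\omega^\circ$.

Rounding $N^\circ$ and $\kappa^\circ$ changes $\log\omega^\circ$ by $O(1/u)$, and changes this denominator by a factor $1+o(1)$. Since $\psi(x+1)=\log x+O(1/x)$, we have
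\begin{equation}\label{eq:centers}
\log(E^*\omega^\circ)=O(1/u),\qquad \log(\widehat E/E)=O(1/u).
\end{equation}
As $1/u=\delta\sigma$, these errors are negligible. So the edge coordinates $w_k^*$ of $\lambda_k^*=1/\mu_k$ satisfy
\begin{equation}\label{eq:refAiry}
(w_k^*)_{k\ge1}\longrightarrow(\mathfrak a_k)_{k\ge1}\qquad\text{as }\delta\to0 .
\end{equation}

\begin{lemma}\label{lem:tight}
For the spectrum $\lambda^*$ we have $\E|S(\ii)|^4\le C$.
\end{lemma}

\begin{proof}
The density of the $\mu_k$ is proportional to
\[
\prod_{k<l}|\mu_k-\mu_l|^{2\theta}\prod_{k=1}^{N^*}\mu_k^{\theta(\kappa^*+1)-1}e^{-\theta\mu_k}.
\]
Evaluate $S$, $S'$ and $f_k$ at $\ii$, and put $\omega=e^{-\ii\sigma}/E^*$. Then $\phi_k:=f_k/\sigma=\omega/(\mu_k-\omega)$, and $\Sigma:=\sum_k\phi_k=u+S/\sigma$.

We integrate by parts along the vector field with components $\mu_k\phi_k=\omega(1+\phi_k)$. There are no boundary terms. The divergence of the field is $-\sum_k\phi_k^2$. The derivative of the logarithm of the density along it is
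\[
-\theta\Bigl(\Sigma^2-\sum_k\phi_k^2\Bigr)+\bigl(\theta(\kappa^*+1)-1\bigr)\Sigma-\theta\omega(N^*+\Sigma).
\]
We also have $\sum_k\phi_k(1+\phi_k)=-S'/\sigma^2$ and $\mu_k\partial_{\mu_k}\phi_k=-\phi_k(1+\phi_k)$. Integrating against $\sigma^2\overline S^2$, we obtain
\begin{equation}\label{eq:loop}
\E\Bigl[\overline S^2\bigl(\theta(S^2+aS+b)+(\theta-1)S'\bigr)\Bigr]
=-2\,\E\Bigl[\overline S\sum_k|f_k|^2(\sigma+\overline f_k)\Bigr],
\end{equation}
where
\[
a=\sigma(2u-\kappa^*+\omega),\qquad b=\sigma^2\bigl(u^2-\kappa^*u+\omega(u+N^*)\bigr).
\]

Both $a$ and $b$ vanish when $(N^*,\kappa^*,\omega)$ is replaced by $(N^\circ,\kappa^\circ,\omega^\circ)$. By \eqref{eq:centers}, $|\omega-\omega^\circ|\le C\sigma u/\rho$. Since $N^\circ\le u$, $\sigma^2u/\rho=\delta$ and $\sigma^3u^2/\rho=1$, it follows that $a$ and $b$ are bounded.

Next, $|f_k|\le\sigma/\sin\sigma\le C$. In particular, all the expectations in \eqref{eq:loop} are finite. Using \eqref{eq:harnack} and \eqref{eq:l2}, we deduce from \eqref{eq:loop} that $\E|S|^4\le C(1+\E|S|^3)$. The claim follows.
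\end{proof}

\subsection{From test functions to eigenvalues}

The next lemma is deterministic.

\begin{lemma}\label{lem:points}
Consider a sequence of centered spectra with $\sigma\to0$, such that $S$ converges to a function $S_\infty$ locally uniformly in the upper half-plane. Then $\sum_k\delta_{w_k}$ converges vaguely on $\R$ to a point measure $\nu$ determined by $S_\infty$. If $x\in\R$ is not an atom of $\nu$, then
\begin{equation}\label{eq:count}
\im\Lambda(\ii)-\pi\,\#\{k:w_k>x\}\longrightarrow\im\int_x^{\ii}S_\infty(w)\,dw,
\end{equation}
where the integral is taken along the segment.
\end{lemma}

\begin{proof}
In the variable $\zeta$ of Lemma \ref{lem:products}, $-S$ is a Nevanlinna function with representing measure $\sum_ke^{\sigma w_k}\delta_{\zeta_k}$. Convergence of Nevanlinna functions implies vague convergence of their measures. On compact sets $\zeta-w\to0$ and $e^{\sigma w}\to1$. This proves the first claim.

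If $x$ is not an atom of $\nu$, then a neighborhood of $x$ is eventually free of the $w_k$. Thus $|\ii-\zeta_k|\le C_x|\zeta-\zeta_k|$ for all $k$ and all $\zeta$ in the image of the segment. On the segment we get
\[
\bigl|S-S|_{\zeta=\ii}\bigr|\le C_x\sum_k\frac{e^{\sigma w_k}}{|\ii-\zeta_k|^2}=C_x\bigl|\im S|_{\zeta=\ii}\bigr| ,
\]
so $S$ is uniformly bounded there. Since $\im\Lambda(x+\ii0)=\pi\,\#\{k:w_k>x\}$ and $\Lambda'=S$, dominated convergence gives \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TW}]
By \eqref{eq:deltaT} we have $\delta\to0$, and hence $\sigma\to0$. It is enough to show that every subsequence has a further subsequence along which the claim holds. Let $\Lambda^*$ and $S^*$ be the functions attached to $\lambda^*$.

By Lemma \ref{lem:tight}, Harnack's inequality and Montel's theorem, $S^*$ is tight for locally uniform convergence in the upper half-plane. Using \eqref{eq:refAiry} and Skorokhod's representation, we may assume along a subsequence that $S^*\to S_\infty$ and $w_k^*\to\mathfrak a_k$ almost surely. Then the measure of Lemma \ref{lem:points} is $\nu=\sum_k\delta_{\mathfrak a_k}$. By \eqref{eq:count}, $\im\Lambda^*(\ii)$ converges to a finite limit $h$, and
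\begin{equation}\label{eq:noescape}
h-\im\int_x^{\ii}S_\infty(w)\,dw=\pi\,\nu\bigl((x,\infty)\bigr)
\end{equation}
for every $x$ that is not an atom of $\nu$.

By Proposition \ref{prop:compare}, for each $d$ the laws of $\jj\Lambda$ and $\jj\Lambda^*$ have the same vague limit. This limit is a probability measure, so the convergence is weak. In particular, $S(\ii)$ is tight, and therefore so is $S$. A holomorphic function is determined by its derivatives at $\ii$. Thus $(\im\Lambda(\ii),S)$ converges in law to $(h,S_\infty)$.

Now apply Skorokhod's representation and Lemma \ref{lem:points} to the product. Relation \eqref{eq:noescape} depends only on the law of $(h,S_\infty)$, so it still holds. Comparing it with \eqref{eq:count}, we find that almost surely
\[
\#\{k:w_k>x\}\longrightarrow\nu\bigl((x,\infty)\bigr)
\]
for every $x$ that is not an atom of $\nu$. Hence each $w_k$ converges to the $k$-th largest point of $\nu$, and $\nu$ is an Airy$_\beta$ point process. By \eqref{eq:centers}, replacing $\widehat E$ by $E$ shifts all the $w_k$ by $O(\delta)$.
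\end{proof}

\section{Pivots and the other two regimes}\label{sec:pivots}

In this section we prove Theorems \ref{thm:cross} and \ref{thm:gauss}. Put $x_k=\lambda_k/(N_0\cdots N_M)$, with $x_k=0$ for $k>N$, and
\[
Z=\frac{Y^*Y}{N_1\cdots N_M}.
\]
In law, $Z=N_0\,U\diag(x)U^*$, where $U$ is a Haar orthogonal (or unitary) matrix independent of $x$.

As in \cite{New}, apply the Gram--Schmidt process to the first $N$ columns of $X_1$, then to the image of the resulting frame under $X_2$, and so on. By Bartlett's decomposition, the pivots $d_1,\dots,d_N$ of $Z$ are independent, and
\begin{equation}\label{eq:pivots}
d_i\overset{d}{=}\prod_{j=1}^M\frac{\chi^2_{\beta(N_j-i+1)}}{\beta N_j}
\end{equation}
with independent factors. The logarithm of the $j$-th factor has mean $\psi(\theta(N_j-i+1))-\log(\theta N_j)$. Its cumulant of order $m\ge2$ is $\psi^{(m-1)}(\theta(N_j-i+1))$.

\begin{proof}[Proof of Theorem \ref{thm:cross}]
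\emph{Uniqueness.} A conjugation invariant probability law on positive definite $k\times k$ matrices is determined by the joint law of its pivots. Indeed, the spherical functions of $GL_k(\F)$ are the averages of $\prod_id_i^{s_i}$ over conjugations, and the spherical transform is injective on finite invariant measures \cite{Gan}, \cite[Chapter IV]{Hel}. So \eqref{eq:lognormal} determines the law of the infinite matrix $H=\sum_mx_m\xi_m\xi_m^*$.

By the law of large numbers, as $k\to\infty$ the nonzero eigenvalues of the first $K$ terms of $H^{(k)}/k$ tend to $x_1,\dots,x_K$. The trace of the remaining terms tends to $\sum_{m>K}x_m$. Hence $x$ is almost surely a function of $H$, and its law is unique.

\emph{Existence and convergence.} Let $N\to\infty$ and $T\to t$. By \eqref{eq:pivots} and the asymptotics of $\psi$, the mean and variance of $\log d_i$ converge to those in \eqref{eq:lognormal}, and the higher cumulants tend to zero. So the pivots converge to independent variables with the laws \eqref{eq:lognormal}.

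We have $\E\sum_kx_k=1$. Along a subsequence, $x$ therefore converges in law coordinatewise, jointly with its sum. Denote the limit by $x^\infty$, and write the limit of the sum as $c+\sum_mx_m^\infty$ with $c\ge0$.

The entries of $Z$ are $Z_{ab}=\sum_mx_m\,N_0U_{am}\overline U_{bm}$. Finitely many entries of $\sqrt{N_0}\,U$ converge to independent standard Gaussians. For fixed $a,b$, the variables $N_0U_{am}\overline U_{bm}$ are exchangeable in $m$, with mean $\mathbf 1_{a=b}$, bounded variance and a constant sum. Hence their covariances are nonpositive. Given $x$, the terms with $m>K$ thus have total mean $\mathbf 1_{a=b}\sum_{m>K}x_m$ and total variance at most
\[
C\sum_{m>K}x_m^2\le\frac CK\Bigl(\sum_mx_m\Bigr)^2 .
\]
It follows that the corners of $Z$ converge in law to those of $cI+\sum_mx^\infty_m\xi_m\xi_m^*$.

The pivots of this matrix are at least $c$. On the other hand, they have the laws \eqref{eq:lognormal}, so they tend to zero in probability as $i\to\infty$. Thus $c=0$ almost surely. Since all the pivots are positive, the matrix has infinite rank, and all the $x_m^\infty$ are positive. So $x^\infty$ has the required property. By uniqueness, the whole sequence converges.
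\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Write $V\asymp V'$ if $\log(V/V')$ is tight. Constants in this proof may depend on $k$. Let $i\le\min(k+1,N)$, and let $e_i$ be the $i$-th elementary symmetric polynomial, with $e_0=1$. By the Cauchy--Binet formula,
\[
d_1\cdots d_i=\sum_{|I|=i}V_I\prod_{m\in I}x_m,\qquad V_I=N_0^i\,\bigl|\det U_{\{1,\dots,i\},I}\bigr|^2 .
\]
Each $V_I$ is distributed as $N_0^i$ times a product of independent variables $\mathrm{Beta}(\theta l,\theta(N_0-i))$, $1\le l\le i$. (These equal $1$ if $N_0=i$.) Hence $\E V_I\le C$ and $\E\log V_I\ge-C$.

Given $x$, the ratio $Q=d_1\cdots d_i/e_i(x)$ is a convex combination of the $V_I$. So $\E Q\le C$, and $\E\log Q\ge-C$ by Jensen's inequality. Therefore $d_1\cdots d_i\asymp e_i(x)$.

Put $R_i=\sum_{m\ge i}x_m$. Every $i$-element set of indices has largest element at least $i$, so $e_i\le e_{i-1}R_i$. Adding one index to an $(i-1)$-element set in all possible ways gives $ie_i\ge e_{i-1}R_i$. We conclude that $R_i\asymp d_i$.

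Let $i\le k$ and $i<N$. By \eqref{eq:pivots}, the variable $\log(d_{i+1}/d_i)$ has mean at most $1-T$ and variance at most $CT$. So $R_{i+1}/R_i\to0$ in probability. If $i=N$, then $R_{i+1}=0$. In both cases
\[
x_i=R_i-R_{i+1}\asymp d_i,\qquad i\le k .
\]

The mean of $\log(N_0\cdots N_Md_i)$ is $m_i+O(1)$, and its variance is $v_i+O(1)$. We have $v_i\ge T/\theta\to\infty$, and every higher cumulant is $O(v_i)$. Thus $(\log(N_0\cdots N_Md_i)-m_i)/\sqrt{v_i}$ is asymptotically standard normal. The $d_i$ are independent, and $\log\lambda_i-\log(N_0\cdots N_Md_i)$ is tight. This completes the proof.
\end{proof}

\end{document}
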